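# Abelianisation of Logarithmic Connections of Arbitrary Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the abelianisation of logarithmic connections from rank two to every rank. For a generic spectral curve $\Sigma\to X$, we show that the nonabelianisation series of Gaiotto–Moore–Neitzke converge on a semiclassical range of abelian connections, even when the Stokes graph is infinite. There they define a fully faithful functor with open image. This image contains every nonresonant connection $\nabla+t\Phi$ for which $\Phi$ has spectral curve $\Sigma$ and $t$ is large in a suitable sector. When the Stokes graph is finite, no restriction on the range is needed, and the image is the category of transverse connections.

## 1 Introduction

Abelianisation replaces a flat vector bundle on a curve $X$ by a flat line bundle on a spectral cover $\pi:\Sigma\to X$. For logarithmic $\mathfrak{sl}_2$-connections, Nikolaev [N] proved that this is an equivalence of categories. His construction reads the line bundle off the Levelt filtrations at the two poles of each Stokes region. In rank $n\ge3$, Stokes rays cross and create new rays [BeNR]. The Stokes graph $\Gamma$ may then be infinite, and its regions need not touch any pole, so neither of his two functors carries over directly.

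**Main result.** Take any spectral curve whose discriminant has simple zeros away from the poles, and rotate it by any phase outside a countable set. Fix nonresonant exponents. Theorem 3.1 then says the following.

- Nonabelianisation converges on an explicit open set of abelian connections, called a *window*. It is an equivalence onto an open full subcategory of rank $n$ logarithmic connections.
- If $\Gamma$ is finite, the same holds for all abelian connections, and the subcategory is described by a transversality condition. For $n=2$ this is the theorem of [N].
- Whether or not $\Gamma$ is finite, every family $\nabla+t\Phi$ with spectral curve $\Sigma$ can be abelianised for large $t$. The holonomies of its abelianisation have the WKB series as their asymptotic expansions.

**Context: earlier work on nonabelianisation.** Spectral networks, their path-lifting rule and nonabelianisation are due to Gaiotto–Moore–Neitzke [GMN1]. They conjectured that this map gives coordinates on an open part of the moduli space, and identified it with Fock–Goncharov coordinates for special networks [GMN2]. Rank two is treated in [HN, N], and on closed surfaces by Horn–Möller [HM], whose decay condition plays the role of our window. For *exact* Lagrangians, sheaf quantisation gives open embeddings [STWZ], but spectral curves are almost never exact.

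In higher rank, Ionita–Morrissey [IM] construct nonabelianisation under finiteness assumptions, and record that its conjectured properties are open for $n>2$. Kuwagaki [K] and Casals–Nho [CN] prove that for a dense set of phases the network exists and is finite below each mass. Kuwagaki deduces nonabelianisation over the Novikov field and conjectures that it converges over $\mathbb C$ [K, Remark 7.3]. We prove this convergence for logarithmic poles. The third statement above is the exact WKB conjecture (compare [ANXZ, Conjecture C.15]) for logarithmic families $\nabla+t\Phi$ and generic phases. Its formal counterpart is due to Arinkin [A].

**Outlook.** For infinite $\Gamma$, we do not know whether the window can be removed, and we do not describe the image by transversality. We do not prove Borel summability. Irregular poles and resonant exponents are not treated.

**Content.** Section 2 proves that the number of Stokes trees grows at most exponentially with their mass (Proposition 2.5). Section 3 deduces convergence and then studies morphisms in the semiclassical limit. The key step is Proposition 3.6. The obstruction to fullness is a single determinant, and because the spectral curve has no real periods, this determinant cannot vanish at nonresonant exponents. That step was suggested by the relation between torsion and closed orbits [HL], although no result of that theory is used.

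## 2 Logarithmic Connections and Spectral Curves

Let $X$ be a compact connected Riemann surface and $D\subset X$ a nonempty finite set. Put $X^\circ=X\setminus D$ and assume $\chi(X^\circ)<0$. Fix $n\ge2$. The letters $K$ and $c$ denote positive constants which may change from line to line.

### 2.1 Levelt Filtrations

A labelled collection of *exponents* $\mu=(\mu_{p,i})$, with $p\in D$ and $1\le i\le n$, is **nonresonant** if $\mu_{p,i}-\mu_{p,j}\notin\mathbb Z$ for $i\ne j$. Let $\mathrm{Conn}^n_X(\mu)$ be the category of logarithmic connections on $(X,D)$ whose residue at $p$ has eigenvalues $\mu_{p,i}$.

For nonresonant $\mu$, restriction to $X^\circ$ identifies this category with the local systems whose monodromy around $p$ has eigenvalues $e^{-2\pi\mathrm i\mu_{p,i}}$ [D]. We use this identification throughout. The **Levelt filtration** at $p$ consists of the sums $F_{p,i}$ of the monodromy eigenlines with labels at most $i$.

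### 2.2 Spectral Curves

A spectral curve $\pi:\Sigma\to X$ is cut out in the total space of $\Omega^1_X(D)$ by a monic polynomial of degree $n$ in the tautological form $\lambda$. We assume that it is **generic**: its discriminant has only simple zeros, none of them in $D$. Then $\Sigma$ is smooth and connected.

Write $B\subset X$ for the branch locus and $R\subset\Sigma$ for the ramification locus, and put $\Sigma^\circ=\pi^{-1}(X^\circ)$. Since $|B|=-n(n-1)\chi(X^\circ)$,
$$\chi(\Sigma^\circ)=n^2\chi(X^\circ).\tag{2.1}$$
For a path $\sigma$ in $\Sigma^\circ$, put $Z(\sigma)=\int_\sigma\lambda$.

Over $x\in X^\circ\setminus B$ lie $n$ points $x_i$ with local forms $\lambda_i$, and we put $\lambda_{ij}=\lambda_i-\lambda_j$. A **trajectory of type $(i,j)$** is an oriented curve in $X^\circ\setminus B$ along which $\lambda_{ij}$ is real and positive. Its **mass** is $\int\lambda_{ij}$.

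At $b\in B$ exactly two sheets collide. In a suitable coordinate their forms are $\lambda_0\pm w\,dz$, where $w^2=z$ and $\lambda_0$ is holomorphic. The three half-lines $\arg z\in\frac{2\pi}3\mathbb Z$ continue to trajectories leaving $b$, called the **primary rays**. At $p\in D$, let $a_{p,i}$ be the residue of $\lambda$ at the preimage $p_i$.

**Definition 2.1.** The curve $\Sigma$ is **strongly saddle-free** if the following hold.

- **(S1)** No path in $\Sigma^\circ$ with ends in $\pi^{-1}(B)$ has $Z\in\mathbb R\setminus\{0\}$. In particular, no cycle does.
- **(S2)** Trajectories of different unordered types share no arc. At $b\in B$, if $k$ is a non-colliding sheet, then $(\lambda_0-\lambda_k)(b)$ is not real on the direction of any primary ray.
- **(S3)** For each $p\in D$, the numbers $\operatorname{Im}a_{p,i}$ are distinct.

**Lemma 2.2.** *For every generic $\Sigma$, the curve $e^{-\mathrm i\theta}\Sigma$ is strongly saddle-free for all but countably many $\theta$.*

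*Proof.* Condition (S1) excludes countably many phases, and (S3) finitely many. At a branch point, the primary rays turn by $2\theta/3$ while the other directions turn by $\theta$. So the second part of (S2) excludes finitely many phases.

On the Galois closure $\widetilde X$ of $\pi$, each $\lambda_{ij}$ is a section of a line bundle of positive degree, so it has a zero. No $\lambda_{kl}$ with $\{k,l\}\ne\{i,j\}$ vanishes there. Hence $\lambda_{ij}/\lambda_{kl}$ is nonconstant, and it is real only on finitely many analytic arcs, which do not depend on $\theta$. A shared arc must lie in one of these. Each of them contains a trajectory of the given type for at most one $\theta$ modulo $\pi$. ∎

From now on $\Sigma$ is strongly saddle-free. By (S1), we can label the sheets at $p$ so that $\operatorname{Re}a_{p,1}<\dots<\operatorname{Re}a_{p,n}$. Choose small disjoint coordinate discs $|z|\le3$ around the poles. We require that on them $\lambda_i=a_i(z)\,dz/z$, and that the real and imaginary parts of $a_i(z)-a_j(z)$ never vanish for $i\neq j$. In such a disc, a trajectory of type $(i,j)$ moves strictly inwards if $i<j$ and strictly outwards if $i>j$.

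Let $X_0\supset X_1$ be the complements of the discs $|z|<1$ and $|z|<2$ respectively. Fix a Riemannian metric on $\Sigma$.

### 2.3 Odd Connections

Let $\mathrm{Conn}^1_\Sigma(\mu)$ be the category of abelian logarithmic connections on $\Sigma$ with residue $-\frac12$ along $R$, residue $\mu_{p,i}$ at $p_i$, and no other poles. Its objects are determined by their restrictions to $\Sigma^\circ$, which we describe as follows.

Fix a meromorphic form $\eta_0$ on $\Sigma^\circ$ whose only poles are simple poles along $R$ with residue $-\frac12$. An **odd connection** of rank $r$ is a connection $d+\eta_0+A$ on $\mathcal O^r_{\Sigma^\circ}$, with $A$ holomorphic. Trivial bundles suffice because every holomorphic bundle on an open Riemann surface is trivial [F, §30].

We write $M(\eta)$ for the result of adding a holomorphic form $\eta$ to $M$. Fix a space $\mathfrak h$ of holomorphic forms that maps isomorphically onto $H^1(\Sigma^\circ;\mathbb C)$.

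An odd connection $L$ of rank one has a class $\xi_L\in H^1(\Sigma^\circ;\mathbb R)$, defined by $|\mathrm{hol}_\gamma L|=e^{-\langle\xi_L,\gamma\rangle}$. For any smooth closed representative $\xi$ of this class, $L$ has a metric off $R$ in which transport along $\sigma$ has norm $e^{-\int_\sigma\xi}$. We norm $H^1(\Sigma^\circ;\mathbb R)$ by the infimum, over representatives, of the supremum norm on $\pi^{-1}(X_0)$.

Put $\mathcal V=\pi_*\mathcal O_{\Sigma^\circ}$, and let $\Phi$ be multiplication by $\lambda$. Off $B$, the bundle $\mathcal V^r$ is the sum of the eigenbundles of $\Phi$. A holomorphic connection $\nabla$ on $\mathcal V^r$ therefore has a **diagonal part** $\nabla^{\rm diag}$, which is a connection over $\Sigma^\circ\setminus\pi^{-1}(B)$.

The diagonal part is odd (compare [A]). To see this, note that the section equal to $g$ on the sheet $w$ and to $0$ on the sheet $-w$ has coordinates $(g/2,\,g/2w)$ in the frame $(1,w)$. So the connection making this frame flat has diagonal part $d-dw/2w$. Any other connection changes the diagonal part by $O(dz/w)$, which is holomorphic.

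### 2.4 Stokes Trees

We consider paths in $\Sigma^\circ\setminus R$ up to homotopy, with the rule that inserting a small loop around a point of $R$ changes the sign. Paths compose from right to left, and a product of non-composable paths is zero. Integer combinations of paths act on odd connections by parallel transport.

**Definition 2.3.** A **Stokes tree** $T$ ending at $x$ with type $(i,j)$, together with its **soliton** $\sigma(T)$ from $x_j$ to $x_i$, is defined recursively.

1. An initial arc of a primary ray, ending at $x$, is a tree, called a *leaf*. Its soliton runs back along sheet $j$, makes a clockwise half-turn around the ramification point, and returns along sheet $i$.
2. Suppose that trees $T_1,\dots,T_r$, with $r\ge2$, end at $y$ with types $(i_0,i_1),\dots,(i_{r-1},i_r)$. Adjoining a trajectory arc of type $(i_0,i_r)$ from the *vertex* $y$ to $x$ gives a tree. Its soliton is $\sigma(T_1)\cdots\sigma(T_r)$, with both ends prolonged along the lifts of this arc.

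All edges have positive mass. The **mass** $m(T)=Z(\sigma(T))$ is the sum of the masses of the edges. Trees that differ only in the length of the last edge belong to the same **wall**.

**Lemma 2.4.**

1. *The types of the trees ending at $x$ generate a strict partial order on the sheets. Trees with the same end and the same type have the same mass.*
2. *No wall reaches a branch point with finite positive mass.*
3. *In the disc around a pole, every edge has type $(i,j)$ with $i<j$. Hence a tree ending in $X_0$ lies in $X_0$.*

*Proof.* A failure of (1) or (2) produces a path forbidden by (S1). For (3), an edge entering the disc has $i<j$, such an edge cannot leave, and the condition $i<j$ is preserved at vertices. ∎

**Proposition 2.5 (exponential bound).** *There is a constant $K$ with the following properties. A tree of mass $m$ in $X_0$ has at most $K(1+m)$ edges, and its soliton has a representative of length at most $K(1+m)$. The trees of mass at most $m$ in $X_0$ belong to at most $Ke^{Km}$ walls.*

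*Proof. Step 1: the number of edges.* Choose small disjoint discs $U_b$ around the branch points, and call the colliding sheets $1,2$. By (S2), we may assume the following for each other sheet $k$. The trajectories of types $(1,k)$ and $(2,k)$ in $U_b$ have their tangents in one convex cone, which contains no vector parallel to a primary ray. Those of types $(k,1)$ and $(k,2)$ use the opposite cone.

Choose $\varepsilon>0$ so that leaves of mass less than $\varepsilon$ stay in $\frac12U_b$, and call these leaves *short*. Decrease $\varepsilon$ so that every chain of trajectory arcs from $\frac12U_b$ to $\partial U_b$ has mass at least $\varepsilon$.

Let $T$ have at least one vertex. Two short leaves at one vertex would have the same type, so each vertex receives at most one. Delete all short leaves. What remains is a tree with $N$ leaves, all of them leaves of $T$, so $1\le N\le m/\varepsilon$. In particular,
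$$\text{every tree other than a short leaf has mass at least }\varepsilon.\tag{2.2}$$
The remaining tree has fewer than $N$ branching vertices and fewer than $2N$ maximal unbranched chains. At each interior vertex of a chain, $T$ absorbs one short leaf.

Suppose four consecutive such vertices were joined by edges of total mass less than $\varepsilon$. These edges stay in one disc $U_b$. Absorbing a short leaf only exchanges the labels $1$ and $2$, so all their tangents lie in one cone. Such a path meets each of the three primary rays at most once, which is a contradiction.

Therefore $T$ has at most $N+6N+3m/\varepsilon\le10m/\varepsilon$ vertices. Each vertex has fewer than $n$ incoming edges, so the bound on edges follows.

*Step 2: intersections.* We use Gabrielov's theorem: the fibres of an analytic map, restricted to a compact semianalytic set, have a bounded number of connected components [BM, Theorem 3.14].

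Cover the preimage of $X_0$ in $\widetilde X$ by finitely many discs, on whose closures the $\lambda_{ij}$ have primitives $S_{ij}$. Choose $h>0$ so that any two intersecting lifts of trajectory arcs of mass at most $h$ lie in one disc. These lifts lie in level sets of the functions $\operatorname{Im}S_{ij}$, so their lengths are bounded. Cutting the edges of a tree into pieces of mass at most $h$ now gives the bound on the length of its soliton.

By (S2), the fibres of $(\operatorname{Im}S_{ij},\operatorname{Im}S_{kl})$ are finite when $\{i,j\}\neq\{k,l\}$. So there is $N_0$ such that two arcs of mass at most $h$ meet with different unordered types at no more than $N_0$ pairs of parameters.

*Step 3: counting.* Working from the leaves to the root, a wall with $e$ edges is determined by the following data.

- A planar rooted tree, for which there are at most $4^e$ choices.
- A primary ray for each leaf, giving at most $(3|B|)^e$ choices.
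- The number of complete pieces of mass $h$ in each non-final edge, giving at most $2^{e+m/h}$ choices.
- The position of the end of each non-final edge on its last piece. This end is an intersection with the last piece of an adjacent incoming edge, so there are at most $N_0^e$ choices in total.

Since $e\le K(1+m)$, the result follows. ∎

### 2.5 The Stokes Graph

The next lemma is the usual scattering rule [GMN1, KS, IM], stated so as to allow tangencies and multiple crossings. Fix $x\in X^\circ\setminus B$ and an ordering of the sheets. For $i<j$, the trajectory of type $(i,j)$ through $x$ has an incoming half and an outgoing half. By (S2) these analytic germs are all distinct, so they are cyclically ordered.

**Lemma 2.6.** *Let $\Delta^-_{ij}$, for $i<j$, be combinations of paths from $x_j$ to $x_i$. Attach $1-\Delta_{ij}^-$ to the incoming halves and $1+\Delta^+_{ij}$ to the outgoing halves. There are unique $\Delta^+_{ij}$ for which the anticlockwise product around $x$ equals $1$. They are given by*
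$$\Delta^+_{ik}=\Delta^-_{ik}+\sum_{\substack{i=i_0<\dots<i_r=k\\ r\ge2}}\kappa_x(i_0,\dots,i_r)\,\Delta^-_{i_0i_1}\cdots\Delta^-_{i_{r-1}i_r}.\tag{2.3}$$
*The integers $\kappa_x(i_0,\dots,i_r)$ depend only on $x$ and on this sequence of sheets, and they are bounded in terms of $n$.*

*Proof.* The $(i,k)$ entry of the product is $\Delta^+_{ik}-\Delta^-_{ik}$ plus products of entries with smaller index difference. Solve by induction on $k-i$. Setting all other variables to zero shows that a coefficient depends only on the cyclic order of the germs of types $(i_a,i_{a'})$ with $a<a'$. There are finitely many such orders. ∎

Let $\kappa(T)$ be the product of these integers over the vertices of $T$. For $x\in X_0\setminus B$, define the **weight**
$$\Delta_{ij}(x)=\sum_T\kappa(T)\,\sigma(T),$$
summed over the trees ending at $x$ with type $(i,j)$. This is a finite sum of paths of equal mass, by Lemma 2.4 and Proposition 2.5. By construction, the weights obey (2.3) at every point.

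**Definition 2.7.** The **Stokes graph** $\Gamma\subset X_0$ consists of $B$ and the points carrying a nonzero weight, marked with their types. It is **finite** if the masses of the nonzero weights are bounded.

A finite $\Gamma$ is a finite graph by Proposition 2.5, and the weights are parallel along its edges.

### 2.6 Transverse Connections

The following condition is modelled on the abelianisations of [GMN1, HN].

**Definition 2.8.** Suppose $\Gamma$ is finite. A connection $E\in\mathrm{Conn}^n_X(\mu)$ is **transverse** to $\Gamma$ if over $X_0\setminus\Gamma$ it has a flat decomposition $E=\bigoplus\Lambda_i$ into lines indexed by the sheets, with two properties.

1. Across an edge of type $(i,j)$, the plane $\Lambda_i\oplus\Lambda_j$ and all lines $\Lambda_l$ with $l\ne j$ are unchanged.
2. Along $\partial X_0$, we have $\Lambda_1\oplus\dots\oplus\Lambda_i=F_{p,i}$.

## 3 Abelianisation

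For constants $\delta,t_0>0$ and a complex number $t$ with $\operatorname{Re}t>t_0$, define the **window**
$$\mathcal W_t=\{\xi\in H^1(\Sigma^\circ;\mathbb R):\ \|\xi-\operatorname{Re}(t\lambda)\|<\delta\operatorname{Re}t\}.$$
If $\Gamma$ is finite, we also call the whole of $H^1(\Sigma^\circ;\mathbb R)$ a window. For a window $\mathcal W$, let $\mathrm{Conn}^1_\Sigma(\mu,\mathcal W)$ be the full subcategory of those $L$ with $\xi_L\in\mathcal W$.

**Theorem 3.1 (abelianisation in arbitrary rank).** *Let $\Sigma$ be a generic, strongly saddle-free spectral curve of degree $n$. There exist $\delta,t_0>0$ such that the following hold.*

1. *For every window $\mathcal W$ and all nonresonant $\mu$, nonabelianisation converges and defines a fully faithful functor*
$$\pi_{\rm ab}:\mathrm{Conn}^1_\Sigma(\mu,\mathcal W)\longrightarrow\mathrm{Conn}^n_X(\mu).$$
*Its essential image is open, and the inverse equivalence $\pi^{\rm ab}$ is holomorphic in the monodromy.*

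2. *If $\Gamma$ is finite, then $\pi_{\rm ab}$ is an equivalence between the whole of $\mathrm{Conn}^1_\Sigma(\mu)$ and the full subcategory of connections transverse to $\Gamma$.*

3. *Let $\nabla$ be a logarithmic connection on a bundle over $X$, and let $\Phi$ be a logarithmic Higgs field on that bundle with spectral curve $\Sigma$. Fix $\vartheta<\pi/2$. For all sufficiently large $t$ with $|\arg t|\le\vartheta$ at which $\nabla+t\Phi$ is nonresonant, there is $L_t$ with class in $\mathcal W_t$ such that $\nabla+t\Phi\cong\pi_{\rm ab}L_t$. This includes all large real $t$. For every loop $\gamma$ in $\Sigma^\circ\setminus\pi^{-1}(B)$ and every $N\geq1$,*
$$\mathrm{hol}_\gamma L_t=\mathrm{hol}_\gamma(\nabla^{\rm diag})\,\exp\Big(-tZ(\gamma)-\sum_{k=1}^{N-1}t^{-k}\oint_\gamma\omega_k+O(|t|^{-N})\Big).\tag{3.1}$$
*Here $\nabla^{\rm diag}+t\lambda+\sum_{k\ge1} t^{-k}\omega_k$ is the formal WKB diagonalisation of $\nabla+t\Phi$.*

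**Remark 3.2.** All the gluing factors below are unipotent, so $\det\pi_{\rm ab}L=\det\pi_*L$ naturally. Adding a flat trivialisation of this line to both sides gives the theorem for $\mathfrak{sl}_n$. For $n=2$, such a trivialisation is the odd structure of [N].

A saddle-free quadratic differential becomes strongly saddle-free after a small rotation, which changes its Stokes graph only by an isotopy [BrS]. Its trees are single leaves, and $\Gamma$ is finite. Definition 2.8 then says that the two Levelt lines on each Stokes region are distinct. So part (2) contains the main theorem of [N].

### 3.1 The Voros Cocycle

Call a piecewise analytic path $\wp$ in $X_0\setminus B$ **admissible** if it satisfies three conditions:

- its ends and corners lie on no wall;
- it crosses all walls transversally;
- it avoids the points where walls of different types meet.

There are countably many walls and countably many such points, so a generic path is admissible.

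By Gabrielov's theorem, $\wp$ crosses each piece of a wall of mass at most $h$ a bounded number of times. Also $|\kappa(T)|\le e^{K(1+m(T))}$, by Lemma 2.6 and Proposition 2.5. Hence
$$\sum_{T\text{ ends on }\wp,\ m(T)\le m}|\kappa(T)|\le K_\wp\,e^{Km},\tag{3.2}$$
where crossings are counted with multiplicity and $K$ is independent of $\wp$.

Define $\mathbb V(\wp)$ by taking the sum of the $n$ lifts of $\wp$ and inserting a factor at each crossing. The factor is $1+\Delta_{ij}$ if $\wp$ crosses the wall from right to left, and $1-\Delta_{ij}$ otherwise. A term of the expanded product whose solitons have total mass $m$ satisfies
$$\operatorname{Re}Z\ge m-K\operatorname{length}(\wp).\tag{3.3}$$
So $\mathbb V(\wp)$ is a formal series of paths, with finitely many terms below each bound on $\operatorname{Re}Z$. It is multiplicative in $\wp$.

**Proposition 3.3.** *The series $\mathbb V(\wp)$ depends only on the homotopy class of $\wp$ in $X_0$.*

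*Proof.* Keep only the trees of mass less than $m$. They form a finite graph. By Lemma 2.6, the product around any of its vertices outside $B$ is $1$, modulo paths of mass at least $m$.

By Lemma 2.4, a small loop around $b\in B$ meets only the three leaves. Continue a flat section around the ramification point, and let $y_k$ be its restriction to the sector $|\arg w-2\pi k/3|<\pi/3$. Then $y_{k+3}=-y_k$. The three factors glue these sections by the relations
$$y_{k+1}=y_k+y_{k+2},\qquad k=0,1,2.\tag{3.4}$$
These are all the same relation, so the product around $b$ is $1$, as in [N].

Now join two paths by a homotopy through paths of length at most $\ell$. By (3.3), passing a vertex changes only terms with $\operatorname{Re}Z\ge m-K\ell$. The same is true of the truncation. Let $m\to\infty$. ∎

### 3.2 The Nonabelianisation Functor

Suppose $\xi_L\in\mathcal W_t$. Represent $\xi_L$ by $\operatorname{Re}(t\lambda)$ plus a form of norm less than $\delta\operatorname{Re}t$. By Proposition 2.5, transport along a soliton of mass $m$ has norm at most
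$$\exp\big(-m\operatorname{Re}t+\delta K(1+m)\operatorname{Re}t\big).\tag{3.5}$$
For an extension of two connections in the same window, the off-diagonal transport is an integral along the soliton. It therefore obeys the same bound, up to a factor $O(1+m)$.

Let $K$ serve in both (3.2) and (3.5), and put $\delta=1/(2K)$ and $t_0=4K$. Then the norms of the weights along $\wp$ are summable. So $\mathbb V(\wp)$ converges absolutely, and locally uniformly in the connection. If $\Gamma$ is finite, $\mathbb V(\wp)$ is a finite sum and no estimate is needed.

By Proposition 3.3, each such connection $M$ now defines a local system $\pi_{\rm ab}M$ on $X_0$, and hence on $X^\circ$. Its fibre at a point $x$ off the walls is $(\pi_*M)_x$. The construction is functorial, faithful and exact, and the monodromy of $\pi_{\rm ab}M$ is holomorphic in $M$.

By Lemma 2.4(3), transport near a pole is block upper triangular, and its diagonal blocks are the transports of $M$. So $\pi_{\rm ab}$ sends $\mathrm{Conn}^1_\Sigma(\mu,\mathcal W)$ to $\mathrm{Conn}^n_X(\mu)$. The Levelt filtration is the **coordinate flag**, whose $i$-th step is the sum of the first $i$ sheets.

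### 3.3 The Semiclassical Limit

In this subsection $t\to\infty$ in a sector $|\arg t|\le\vartheta<\pi/2$. A family of connections is **bounded** if its connection matrices are locally uniformly bounded. For odd connections this refers to the matrices $A$.

**Proposition 3.4.** *Let $M$ range over a bounded family of odd connections of rank $r$. For large $t$, the local system $\pi_{\rm ab}M(t\lambda)$ is defined. On a fixed neighbourhood of $X_1$, there is an isomorphism $\Psi$ from it to $(\mathcal V^r,\nabla_t+t\Phi)$ such that:*

1. *the holomorphic connections $\nabla_t$ form a bounded family;*
2. *$\nabla_t^{\rm diag}=M+O(1/t)$, locally uniformly off $\pi^{-1}(B)$;*
3. *along $\partial X_1$, the map $\Psi$ preserves the coordinate flag up to $O(1/t)$.*

*Proof.* Transport along a soliton of mass $m$ is $O(e^{-m\operatorname{Re}t+Km})$. By (3.2), this gives convergence. It also shows that, on a fixed path, the trees of mass at least $m_0>0$ contribute $O(e^{-m_0\operatorname{Re}t/2})$ in total.

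*Step 1: the model at a branch point.* Near the ramification point over $b$, choose a bounded frame $f$ in which $M=d-dw/2w$. Let $\nabla_b$ be the connection that makes $(f,wf)$ flat and equals $M$ on the other sheets. Then $\nabla_b^{\rm diag}=M$.

After removing the scalar factor $e^{-t\int\lambda_0}$, the flat sections $u_0f+u_1wf$ of $\nabla_b+t\Phi$ satisfy
$$u_0=-u_1'/t,\qquad u_1''=t^2zu_1.$$
Put $\varpi=e^{2\pi\mathrm i/3}$. We use two classical facts about the Airy function [O]. First, $\sum_{k=0}^2\varpi^k\mathrm{Ai}(\varpi^k\zeta)=0$. Second, on closed subsectors of $|\arg\zeta|<\pi$,
$$\mathrm{Ai}(\zeta)=\frac{\zeta^{-1/4}}{2\sqrt\pi}\,e^{-\frac23\zeta^{3/2}}\big(1+O(\zeta^{-3/2})\big),$$
and this expansion may be differentiated.

Consider the solutions $u_1=(-\varpi)^k\mathrm{Ai}(\varpi^kt^{2/3}z)$. They satisfy (3.4). Up to a common constant, they are asymptotic to the sections $y_k=w^{1/2}e^{-2tw^3/3}f$. On each sector between primary rays we thus obtain a flat isomorphism
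$$Y:\pi_*M(t\lambda)\to(\mathcal V^r,\nabla_b+t\Phi).$$
Since $\vartheta<\pi/2$, we have $Y=1+O(1/t)$ on a slightly larger sector, locally uniformly away from $b$. By (3.4), these maps identify $\nabla_b+t\Phi$ with the local system glued using the three leaves alone.

*Step 2: charts.* Measure paths by $\int\max_i|\lambda_i|$. Choose discs $U_b$ so small that the leaves in $2U_b$ are short and $2U_b$ has diameter less than $\varepsilon\cos\vartheta/100$. By (2.2), the trees ending outside $\bigcup\frac14U_b$ have mass at least some $\varepsilon'\in(0,\varepsilon]$.

Cover $X_1\setminus\bigcup\frac12U_b$ by finitely many discs $U_\alpha\subset X_0\setminus\bigcup\frac14U_b$ of diameter less than $\varepsilon'\cos\vartheta/100$. Choose a base point off the walls in every disc, including the $U_b$. We take the $U_\alpha$ that meet $U_b$ small enough to lie in $2U_b$, and in the enlargement of the sector containing their base point.

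Let $\psi_\alpha$ be the flat isomorphism from $\pi_{\rm ab}M(t\lambda)$ to $\pi_*M(t\lambda)$ over $U_\alpha$ which is the identity at the base point. Let $\psi_b$ be the flat isomorphism to $\nabla_b+t\Phi$ which equals $Y$ at the base point.

We compute the transition functions along fixed admissible paths between base points. Between $U_\alpha$ and $U_{\alpha'}$, every tree has mass at least $\varepsilon'$. Between $U_b$ and $U_\alpha$, every tree not accounted for by $Y$ has mass at least $\varepsilon$. By our choice of diameters, their decay outweighs the growth of the abelian transports. So on overlaps
$$\psi_\alpha\psi_{\alpha'}^{-1}=1+O(e^{-c|t|}),\qquad\psi_b\psi_\alpha^{-1}=Y\big(1+O(e^{-c|t|})\big)=1+O(1/t).\tag{3.6}$$

*Step 3: gluing.* Combine the charts by a fixed partition of unity into a smooth isomorphism $\psi$. By (3.6), $\beta=(\bar\partial\psi)\psi^{-1}$ is $O(1/t)$.

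Trivialise $\mathcal V$. On a relatively compact domain of an open Riemann surface, the Cauchy kernel of [BeS] gives a right inverse $P$ of $\bar\partial$ which is bounded in the supremum norm. Solve $g=1-P(g\beta)$ by a Neumann series. Then $\Psi=g\psi$ is holomorphic.

On each chart, $\Psi$ differs from the chart map by a holomorphic factor $1+u$ with $u=O(1/t)$. This proves (3). By Cauchy's estimates, this factor changes the model connection by $t[u,\Phi]+O(1/t)$. The commutator term is bounded and has no diagonal part, which proves (1) and (2). ∎

**Lemma 3.5.** *Let $\nabla_k$ and $\nabla_k'$ be bounded sequences of holomorphic connections on $\mathcal V^r$ and $\mathcal V^{r'}$ over a fixed neighbourhood of $X_1$. Suppose their diagonal parts tend to odd connections $M$ and $M'$. Let $t_k\to\infty$ in the sector, and let $\varphi_k$ be a morphism from $\nabla_k+t_k\Phi$ to $\nabla'_k+t_k\Phi$ with $\sup_{X_1}|\varphi_k|=1$. Assume one of the following:*

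*(a) all $t_k$ are real;*

*(b) the blocks $(\varphi_k)_{ij}$ with $i>j$ tend to zero uniformly on $\partial X_1$.*

*Then a subsequence converges uniformly on $X_1$ to the direct image of a nonzero morphism $M\to M'$.*

*If (a) or (b) holds for every such sequence $\varphi_k$, then for large $k$ the space of morphisms has dimension at most $\dim\mathrm{Hom}(M,M')$.*

*Proof.* On the annuli $2\le|z|\le3$, the blocks of $\varphi=\varphi_k$ satisfy
$$d\varphi_{ij}+t_k\lambda_{ij}\varphi_{ij}=O(1).$$
Suppose $x\in\partial X_1$ is the end of a curve of fixed length in the annulus, along which $\operatorname{Re}(t_k\lambda_{ij})\ge c|t_k|$ on unit tangent vectors. Integrating the equation gives $\varphi_{ij}(x)=O(1/t_k)$.

In case (a), the boundary circle with a suitable orientation is such a curve for all $i\ne j$, since $\operatorname{Im}(a_i-a_j)\neq0$. In case (b), the inward trajectory is such a curve for $i<j$. So in both cases all off-diagonal blocks tend to zero on $\partial X_1$.

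The diagonal blocks have bounded derivatives on $\partial X_1$. Hence a subsequence converges uniformly on $\partial X_1$, and by the maximum principle on $X_1$. The limit has norm $1$.

Dividing the equation for $\varphi_k$ by $t_k$ shows that the limit commutes with $\Phi$. The diagonal blocks of the equation do not contain $t_k$, so the limit is a flat section of $\mathrm{Hom}(M,M')$. This connection is holomorphic on $\Sigma^\circ$, so the section extends over $\Sigma^\circ$.

For the last claim, the first part shows that the $L^2$ norm and the supremum norm on $X_1$ are uniformly equivalent on morphisms. So $L^2$-orthonormal families subconverge to orthonormal families. ∎

### 3.4 The Abelianisation Functor

**Proposition 3.6.** *Let $L,L'\in\mathrm{Conn}^1_\Sigma(\mu,\mathcal W)$, with $\mu$ nonresonant. Then every morphism $\pi_{\rm ab}L\to\pi_{\rm ab}L'$ comes from a morphism $L\to L'$.*

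*Proof.* We twist both connections by a rank-one local system $\chi$ in the torus $\mathbb T=\mathrm{Hom}(H_1(\Sigma^\circ;\mathbb Z),\mathbb C^\times)$. Write $\chi^\gamma$ for its holonomy along $\gamma$, and put $\xi_\chi=-\log|\chi|$.

Let $\mathcal U$ be the set of $\xi$ for which $\xi_L+\xi$ and $\xi_{L'}+\xi$ lie in a common window. This set is open, and it contains $s\operatorname{Re}\lambda$ for all $s\ge0$. It is convex, because the inequalities defining $\mathcal W_t$ are jointly convex in $(\xi,t)$. Put $\mathcal D=\{\chi:\xi_\chi\in\mathcal U\}$.

*Step 1: a determinant.* Let $h^0,h^1$ be the dimensions of the cohomology groups of $\mathrm{Hom}(L,L')$ on $\Sigma^\circ$. Choose a space $H$ of holomorphic forms with values in $\mathrm{Hom}(L,L')$ that maps isomorphically onto its first cohomology. Each $\nu\in H$ defines an extension $M_\nu$ of $L$ by $L'$, which splits only for $\nu=0$.

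Choose a base point $x$ off the walls, and free generators $\wp_1,\dots,\wp_q$ of $\pi_1(X_0,x)$. Identify the fibres of $\chi$ over $x$ with one another along fixed paths. The monodromy of $\pi_{\rm ab}(M_\nu\otimes\chi)$ along $\wp_l$ then has the form
$$\begin{pmatrix}\rho'_l&e_l(\nu)\\0&\rho_l\end{pmatrix}.$$
It is holomorphic in $\chi\in\mathcal D$, and $e_l$ is linear in $\nu$.

Let $Q\subset\mathrm{Mat}_n(\mathbb C)$ be a complement to the matrices induced by morphisms $L\to L'$. Consider the linear map
$$Q\oplus H\to\mathrm{Mat}_n(\mathbb C)^q,\qquad(\varphi,\nu)\mapsto\big(e_l(\nu)+\rho'_l\varphi-\varphi\rho_l\big)_l.\tag{3.7}$$
By (2.1), its source has dimension $n^2-h^0+h^1=n^2q$. So it has a determinant $\tau(\chi)$, which is holomorphic on $\mathcal D$. A morphism that does not come from $\Sigma$ gives a nonzero kernel element with $\nu=0$. It therefore suffices to prove that $\tau(1)\ne0$.

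*Step 2: the semiclassical region.* Call $\chi$ *resonant* if $L\otimes\chi$ has equal monodromies at two points over the same pole. For $\vartheta<\pi/2$ and large $s_0$, the open convex set
$$S=\{\xi:\ \|\xi-\operatorname{Re}(s\lambda)\|<1\text{ for some }s\text{ with }|\arg s|<\vartheta,\ \operatorname{Re}s>s_0\}$$
lies in $\mathcal U$. We claim that, if $s_0$ is large enough, $\tau(\chi)\ne0$ for every nonresonant $\chi$ with $\xi_\chi\in S$.

Otherwise there are nonresonant zeros $\chi_k$, given by connections $d+\eta_k+s_k\lambda$ with $s_k\to\infty$ and $\eta_k$ convergent in $\mathfrak h$. Take nonzero kernel elements $(\varphi_k,\nu_k)$ of (3.7). After passing to a subsequence and rescaling, one of two cases occurs.

- All $\nu_k$ vanish. Put $M_k=M=L'$.
- We have $\nu_k\to\nu\ne0$. Put $M_k=M_{\nu_k}$ and $M=M_\nu$. In this case $\varphi_k$ splits the extension $\pi_{\rm ab}(M_k\otimes\chi_k)$.

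In both cases,
$$\dim\mathrm{Hom}\big(\pi_{\rm ab}(L\otimes\chi_k),\,\pi_{\rm ab}(M_k\otimes\chi_k)\big)>h^0=\dim\mathrm{Hom}(L,M).$$
These morphisms preserve the generalised eigenspaces of the monodromy at each pole. Since $\chi_k$ is nonresonant, they preserve the coordinate flags. By Proposition 3.4, hypothesis (b) of Lemma 3.5 holds, and that lemma contradicts the inequality.

*Step 3: removing the resonances.* The resonant locus is a finite union of hypersurfaces $\chi^{\gamma_\alpha}=c_\alpha$, with each $\gamma_\alpha$ primitive. Each $Z(\gamma_\alpha)$ is nonzero, being a nonzero rational multiple of some $2\pi\mathrm i(a_{p,i}-a_{p,j})$. Since $\mathcal U$ is convex, each hypersurface meets $\mathcal D$ in a connected set.

Divide $\tau$ by each $\chi^{\gamma_\alpha}-c_\alpha$, raised to the order of vanishing of $\tau$ along that hypersurface. The quotient $\tau_0$ is holomorphic on $\mathcal D$ and vanishes identically on none of the hypersurfaces. Its zeros over $S$ lie in the resonant locus by Step 2, and they have pure codimension one. So it has no zeros over $S$.

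As $S$ is convex, over $S$ we can write
$$\tau_0=\chi^{\gamma_0}e^{G},\qquad G=\sum_\gamma b_\gamma\chi^\gamma,$$
with a convergent Laurent series $G$. The sets $S$ for different $\vartheta$ overlap. Hence $\gamma_0$ and the coefficients $b_\gamma$ with $\gamma\ne0$ do not depend on $\vartheta$.

*Step 4: only real periods contribute.* Suppose $Z(\gamma)\notin[0,\infty)$. Choose a ray in the half-plane $\operatorname{Re}s>0$ on which $\operatorname{Re}(sZ(\gamma))<0$ and all $\operatorname{Re}(sZ(\gamma_\alpha))$ are nonzero. Choose $\vartheta$ so that the sector contains this ray.

Let $s\to\infty$ along the ray, and consider the compact torus $\xi_\chi=\operatorname{Re}(s\lambda)$. On it, the entries of (3.7) are $O(e^{K|s|})$, and the factors $\chi^{\gamma_\alpha}-c_\alpha$ stay away from zero. So $\operatorname{Re}G\le K|s|$. The mean of $\operatorname{Re}G$ over the torus is the constant $\operatorname{Re}b_0$. Hence its $L^1$ norm, and therefore each of its Fourier coefficients, is $O(|s|)$:
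$$b_\gamma\,e^{-\operatorname{Re}(sZ(\gamma))}+\overline{b_{-\gamma}}\;e^{\operatorname{Re}(sZ(\gamma))}=O(|s|).$$
This forces $b_\gamma=0$. By (S1), it follows that $b_\gamma=0$ unless $Z(\gamma)=0$.

Finally, let $\chi_s$ be the holonomy of $d+s\lambda$, so that $\chi_s^\gamma=e^{-sZ(\gamma)}$. For large real $s$, we have shown that $\tau_0(\chi_s)$ is a nonzero constant multiple of $e^{-sZ(\gamma_0)}$. Since $\chi_s\in\mathcal D$ for all $s\ge0$, this identity continues analytically to $s=0$. So $\tau_0(1)\ne0$. The point $\chi=1$ is nonresonant, and therefore $\tau(1)\ne0$. ∎

*Proof of Theorem 3.1(1).* Convergence and faithfulness were shown in §3.2, and fullness is Proposition 3.6. We define the **abelianisation functor** $\pi^{\rm ab}$ as the inverse equivalence on the essential image.

To prove openness, let $\rho_\eta\in\mathrm{GL}_n^q$ be the monodromy of $\pi_{\rm ab}L(\eta)$, for small $\eta\in\mathfrak h$. Consider the holomorphic map
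$$(\eta,g)\mapsto g\rho_\eta g^{-1},\qquad g\in\mathrm{PGL}_n.\tag{3.8}$$
Suppose $(\eta,g)$ and $(\eta',g')$ have the same image. By nonresonance and continuity, $L(\eta)$ and $L(\eta')$ then have the same labelled monodromies over $D$. Proposition 3.6 gives $\eta=\eta'$ and $g=g'$.

By (2.1), the source and target of (3.8) both have dimension $n^2q$. An injective holomorphic map between manifolds of equal dimension is an open embedding. ∎

*Proof of Theorem 3.1(2).* The connection $\pi_{\rm ab}L$ is transverse by construction. Conversely, let $E$ be transverse. Across an edge of type $(i,j)$, identify the two lines $\Lambda_j$ through the quotient $(\Lambda_i\oplus\Lambda_j)/\Lambda_i$. This glues the lines into a rank-one local system $L$ away from the fibres over the vertices. The identity of $E$ across the edge, from right to left, becomes $1+\Delta'$, where $\Delta':L_j\to L_i$ is flat.

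At a vertex outside $B$, the factors are simultaneously triangular by Lemma 2.4(1). So $L$ has no monodromy there, and the $\Delta'$ satisfy (2.3).

At a branch point, the colliding sheets give three distinct lines in one plane. Choose generators of these lines satisfying (3.4). Then $L$ has monodromy $-1$ around the ramification point, and on each primary ray $\Delta'$ is transport along the soliton. In particular, $L$ is odd.

We claim that on every edge, $\Delta'$ is the weight $\Delta$ evaluated on $L$. If not, take an offending edge of least initial mass. It does not start at a branch point, nor on $\partial X_0$ by Lemma 2.4(3). The incoming edges of $\Gamma$ that contribute to its equation (2.3) have smaller initial mass, by Lemma 2.4(1). So $\Delta'=\Delta$ on them, and hence on the given edge, which is a contradiction.

Thus $E\cong\pi_{\rm ab}L$. Condition (2) of Definition 2.8 shows that $L$ has the monodromies prescribed by $\mu$. ∎

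### 3.5 Abelianisation of WKB Families

*Proof of Theorem 3.1(3).* By the spectral correspondence [BNR], the Higgs bundle is the direct image of a line bundle on $\Sigma$. Over $X^\circ$ we may therefore identify it with $(\mathcal V,\Phi)$. Put
$$L^0=\nabla^{\rm diag},\qquad E_{\eta,t}=\pi_{\rm ab}L^0(\eta+t\lambda).$$
Here $\eta$ lies in a closed ball $\mathcal K\subset\mathfrak h$ around $0$, small enough to embed in $\mathbb T$. For large $t$, the classes of all the $L^0(\eta+t\lambda)$ lie in $\mathcal W_t$.

We use the following *a priori estimate*. Let $\nabla'_t$ be a bounded family of connections near $X_1$ whose diagonal parts tend to $L^0$. Consider nonzero morphisms $E_{\eta,t}\to\nabla'_t+t\Phi$ with $\eta\in\mathcal K$, which satisfy (a) or (b) of Lemma 3.5 in the gauge of Proposition 3.4. Then $\eta\to0$ as $t\to\infty$, and the morphisms are invertible for large $t$.

Indeed, by Lemma 3.5, any subsequential limit is a nonzero morphism $L^0(\eta_\infty)\to L^0$. So $\eta_\infty=0$, and the limit is a nonzero scalar.

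*Step 1: real $t$.* By Proposition 3.4, write $E_{0,t}\cong\nabla_t+t\Phi$ near $X_1$. For $u\in[0,1]$, consider
$$E^u=(1-u)\nabla_t+u\nabla+t\Phi.$$
These connections are flat, since they are holomorphic on a curve. Let $J$ be the set of $u$ for which there is a nonzero morphism $E_{\eta,t}\to E^u$ with $\eta\in\mathcal K$. The set $J$ contains $0$, and it is closed because $\mathcal K$ is compact.

For large $t$, the a priori estimate shows that every such morphism is invertible and that $\eta$ is interior to $\mathcal K$. The monodromy of $L^0(\eta+t\lambda)$ at $p_i$ has modulus $\exp(2\pi t\operatorname{Im}a_{p,i}+O(1))$, so this connection is nonresonant by (S3). As (3.8) is open, $J$ is open. Hence $1\in J$.

The exponents of $\nabla+t\Phi$ are holomorphic functions $\mu_{p,i}(t)=ta_{p,i}+O(1)$ for large $t$. Comparing moduli shows that the monodromy of $L^0(\eta+t\lambda)$ at $p_i$ is $e^{-2\pi\mathrm i\mu_{p,i}(t)}$. We express this by saying that the *labels match*.

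*Step 2: complex $t$.* We first show that, for nonresonant $t$, the Levelt filtration of $\nabla+t\Phi$ on $\partial X_1$ is within $O(1/t)$ of the coordinate flag.

Follow the spiral $z=z_0e^{-u\bar t/|t|}$, $u\ge0$, from a boundary point $z_0$ into the pole. In an eigenframe of $\Phi$ that is holomorphic at the pole, flat sections satisfy
$$dv/du=\big(|t|\operatorname{diag}(a_l(z))+O(1)\big)v.$$
Let $\varrho$ be the norm of the last $n-i$ components of $v$, divided by the norm of the first $i$. Then
$$\varrho'\ge c|t|\varrho-K(1+\varrho)^2.$$
So if $\varrho(0)>4K/(c|t|)$, then $\varrho\ge1$ from some point on. In that case $v$ grows with exponential rate at least $|t|\operatorname{Re}a_{p,i+1}-O(1)$. But sections of $F_{p,i}$ have rate at most $|t|\operatorname{Re}a_{p,i}+O(1)$. They therefore satisfy $\varrho(0)=O(1/t)$, as claimed.

The resonant values of $t$ are discrete, so the large nonresonant $t$ in the sector form a connected set. Within it, consider those $t$ admitting a nonzero morphism $E_{\eta,t}\to\nabla+t\Phi$ with $\eta\in\mathcal K$ and matching labels. This subset is closed, and it is nonempty by Step 1.

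Such a morphism preserves Levelt filtrations, so it satisfies (b). By the a priori estimate it is invertible, with $\eta$ interior to $\mathcal K$. By (3.8), the subset is also open, and so it is everything.

We obtain isomorphisms $\varphi_t:E_{\eta_t,t}\to\nabla+t\Phi$ with $\eta_t\to0$. Let $L_t$ be the extension of $L^0(\eta_t+t\lambda)$ to $\Sigma$ with residues $\mu_{p,i}(t)$. By §2.1, $\pi_{\rm ab}L_t\cong\nabla+t\Phi$ as logarithmic connections.

*Step 3: asymptotics.* Off $B$, there is a unique formal gauge transformation $1+\sum_{k\ge1}t^{-k}g_k$, with each $g_k$ off-diagonal, that diagonalises $\nabla+t\Phi$ [W, §§25–26]. This defines the forms $\omega_k$. Its truncation $g^{(N)}$ at order $N$ diagonalises up to $O(t^{-N})$.

Normalise $\varphi_t$ as in Lemma 3.5. All its limits are nonzero scalars. In the charts of Proposition 3.4, put
$$f=(g^{(N)})^{-1}\varphi_t\,\psi_\alpha^{-1}\quad\text{on }U_\alpha\cap X_1.$$
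This matrix is bounded, and its diagonal entries are bounded away from zero. For $i\ne j$,
$$t\lambda_{ij}f_{ij}=-df_{ij}+O(1)f_{ij}+O(t^{-N}).$$
Applying Cauchy's estimates $N$ times on shrinking discs gives $f_{ij}=O(t^{-N})$.

The entries $f_{ii}$ intertwine $L_t$ with the truncated WKB connection up to $O(t^{-N})$. By (3.6), they agree on overlaps up to $O(e^{-c|t|})$. Move $\gamma$ so that it lies over the interior of $X_1\setminus\bigcup U_b$, and integrate along it. This gives (3.1). ∎

## References

- [A] D. Arinkin, *Moduli of connections with a small parameter on a curve*, arXiv:math/0409373.
- [ANXZ] A. Alekseev, A. Neitzke, X. Xu, Y. Zhou, *WKB asymptotics of Stokes matrices, spectral curves and rhombus inequalities*, arXiv:2403.17906.
- [BeNR] H. Berk, W. Nevins, K. Roberts, *New Stokes' line in WKB theory*, J. Math. Phys. 23 (1982).
- [BeS] H. Behnke, K. Stein, *Entwicklung analytischer Funktionen auf Riemannschen Flächen*, Math. Ann. 120 (1949).
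- [BM] E. Bierstone, P. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988).
- [BNR] A. Beauville, M. S. Narasimhan, S. Ramanan, *Spectral curves and the generalised theta divisor*, J. Reine Angew. Math. 398 (1989).
- [BrS] T. Bridgeland, I. Smith, *Quadratic differentials as stability conditions*, Publ. Math. IHÉS 121 (2015).
- [CN] R. Casals, Y. J. Nho, *Spectral networks and Betti Lagrangians*, arXiv:2504.08144.
- [D] P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970.
- [F] O. Forster, *Lectures on Riemann Surfaces*, Springer, 1981.
- [GMN1] D. Gaiotto, G. Moore, A. Neitzke, *Spectral networks*, Ann. Henri Poincaré 14 (2013).
- [GMN2] D. Gaiotto, G. Moore, A. Neitzke, *Spectral networks and snakes*, Ann. Henri Poincaré 15 (2014).
- [HL] M. Hutchings, Y.-J. Lee, *Circle-valued Morse theory, Reidemeister torsion, and Seiberg–Witten invariants of 3-manifolds*, Topology 38 (1999).
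- [HM] J. Horn, M. Möller, *Betti abelianization for closed surfaces*, arXiv:2612.19268.
- [HN] L. Hollands, A. Neitzke, *Spectral networks and Fenchel–Nielsen coordinates*, Lett. Math. Phys. 106 (2016).
- [IM] M. Ionita, B. Morrissey, *Spectral networks and non-abelianization*, arXiv:2103.12285.
- [K] T. Kuwagaki, *On the generic existence of WKB spectral networks/Stokes graphs*, arXiv:2408.05399.
- [KS] M. Kontsevich, Y. Soibelman, *Affine structures and non-Archimedean analytic spaces*, Progr. Math. 244 (2006).
- [N] N. Nikolaev, *Abelianisation of logarithmic $\mathfrak{sl}_2$-connections*, Selecta Math. 27 (2021); arXiv:1902.03384.
- [O] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
- [STWZ] V. Shende, D. Treumann, H. Williams, E. Zaslow, *Cluster varieties from Legendrian knots*, Duke Math. J. 168 (2019).
- [W] W. Wasow, *Asymptotic Expansions for Ordinary Differential Equations*, Interscience, 1965.
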